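\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOper\dv{div}

\begin{document}

\title[Stochastic vortices and 3D Navier--Stokes]{Mean-field limit of stochastic vortex particles and filaments for the three-dimensional Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
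We derive the three-dimensional Navier--Stokes equations on the torus from $N$ stochastic vortex elements, on every time interval on which the limit is smooth. The elements need not be identical, and their vector-valued weights evolve by vortex stretching. The main hypothesis is that each element is small in the scaling-critical Morrey norm. For vortex particles the core may be as small as $N^{-1}(\log N)^{C}$, which is the critical scale up to the logarithm and lies far below the particle spacing $N^{-1/3}$. For vortex filaments it may be as small as $\exp(-N^{c})$. For smooth blobs and tubes of these radii the result holds with the exact Biot--Savart law. The convergence is quantitative and holds in $C^1$ for each of the $N$ Lagrangian flows.

The stretching kernel is not locally integrable, and the velocity seen by an element depends on that element's own noise. We treat both difficulties with It\^o's formula for pairs of material points, a change of measure along each trajectory, and an $L^2$ estimate for a corrected empirical vorticity.
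\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study $N\ge2$ interacting vortex elements on $\T^3=\R^3/\mathbb Z^3$. The $j$-th element starts as a finite $\R^3$-valued measure $\omega_j^0$ and is carried by its own stochastic flow $X_j$:
\begin{equation}\label{IPS}
\begin{gathered}
\mathrm dX_i(t,x)=u_i(t,X_i(t,x))\ud t+\sqrt2\ud B_i(t),\qquad X_i(0,x)=x,\\
u_i=\sum_{j\ne i}\cK_N\,\omega_j,\qquad \omega_j(t)=X_j(t)_\#\big(\nabla X_j(t)\,\omega_j^0\big).
\end{gathered}
\end{equation}
The $B_i$ are independent Brownian motions in $\R^3$. The operator $\cK_N$ is either the Biot--Savart law $\cK=\curl(-\Delta)^{-1}$ or its version $\cK P_{\eps^2}$ with a Gaussian core of radius $\eps$, where $P_s=e^{s\Delta}$. The total vorticity $\omega^N=\sum_j\omega_j$ is expected to approach a solution of the Navier--Stokes equations
\begin{equation}\label{NS}
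\partial_t\omega+(u\cdot\nabla)\omega=(\omega\cdot\nabla)u+\Delta\omega,\qquad u=\cK\omega,\qquad \omega=\curl u.
\end{equation}

The first guiding example is the random vortex particle method, in which $\omega_j^0=N^{-1}w_j\delta_{x_j}$ with $w_j\in\R^3$. If $K_\eps$ is the kernel of $\nabla(-\Delta)^{-1}P_{\eps^2}$, the positions and weights solve
\begin{equation}\label{vorton}
\mathrm dX_i=\frac1N\sum_{j\ne i}K_\eps(X_i-X_j)\times w_j\ud t+\sqrt2\ud B_i,\qquad
\dot w_i=\frac1N\sum_{j\ne i}(w_i\cdot\nabla)K_\eps(X_i-X_j)\times w_j .
\end{equation}
The second is a system of closed vortex filaments, $\omega_j^0=N^{-1}w_j[\gamma_j]$. Here $w_j\in\R$ is a circulation and $[\gamma]$ is the tangent measure of the curve $\gamma$. Then $\omega_j(t)=N^{-1}w_j[X_j(t,\gamma_j)]$.

For parallel straight filaments nothing is stretched, and \eqref{IPS} becomes the planar stochastic vortex model with circulations $w_j/N$. Wang, Zhao and Zhu \cite{WZZ} proved the mean-field limit of that model in $\R^2$, without a core, for deterministic, signed and unbounded weights. They left singular kernels with time-dependent weights for future work \cite[Remark 1.1]{WZZ}. The three-dimensional vortex model is the basic physical instance of that problem. Its weights are driven by $\nabla K_\eps$, and $|\nabla K_0(x)|\sim|x|^{-3}$ is not locally integrable.

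\begin{remark}\label{rem:scale}
The following scaling argument, which is not used in the proofs, locates the critical core size in \eqref{vorton}. Two particles at distance $r\ge\eps$ stay at that distance for a time of order $r^2$ and strain each other at a rate $1/(Nr^3)$. Such an encounter changes the weights by about $1/(Nr)$, and each particle has about $Nr$ such encounters per unit time. Hence at $\eps\sim1/N$ binary collisions compete with the mean field. For filaments the effect of an encounter is of order $1/N$ at every scale.
\end{remark}

\subsection{Main results}
Fix a smooth solution of \eqref{NS} on $[0,T]\times\T^3$. Let $\bar X_i$ be the flow of
\[
\mathrm d\bar X_i=u(t,\bar X_i)\ud t+\sqrt2\ud B_i,\qquad \bar X_i(0,x)=x.
\]
These flows are independent and identically distributed. Let $\eps\in(0,\frac12]$, $\lambda>0$, $M\ge1$, and put
\[
\ell=\log(N/\eps).
\]
We impose the following conditions on the deterministic elements $\omega_j^0$ and on the kernel.
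\begin{description}
\item[$(\mathbb W_\lambda)$] For all $j$ and all $s\in[\eps^2,1]$, $\ \big\|P_s|\omega_j^0|\big\|_\infty\le\lambda/s$.
\item[$(\mathbb H_\lambda)$] For all $s\in[\eps^2,1]$,
\[
\Big\|P_s\sum_j|\omega_j^0|\Big\|_\infty\le M\Big(1+\frac\lambda s\Big),\qquad\text{and}\qquad\Big\|\sum_j\omega_j^0-\omega(0)\Big\|_{H^{-2}}^2\le\lambda .
\]
\item[$(\mathbb K)$] Either (a) $\cK_N=\cK P_{\eps^2}$, or (b) $\cK_N=\cK$, the $\omega_j^0$ are smooth, and $N+\sum_j\|\omega_j^0\|_{C^{1/2}}\le\eps^{-1/12}$.
\end{description}
In case (b) the kernel is not regularized, and $\eps$ only records the size of the data.

Up to constants, $(\mathbb W_\lambda)$ says that $|\omega_j^0|(B_r)\le\lambda r$ for balls of radius $r\ge\eps$. This is the scale-invariant Morrey norm used by Giga and Miyakawa \cite{GM}. Condition $(\mathbb H_\lambda)$ says that the elements are spread out and approximate $\omega(0)$. No exchangeability is assumed.

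\medskip\noindent\textbf{Examples.}
\begin{enumerate}
\item Particles satisfy $(\mathbb W_\lambda)$ with $\lambda\approx\max_j|w_j|/(N\eps)$.
\item Filaments whose length in balls of radius $r$ is $O(r)$ satisfy it with $\lambda\approx\max_j|w_j|/N$, for every $\eps$. This is a negative power of $N$ for the signed and unbounded weights of \cite{WZZ}.
\end{enumerate}

\begin{theorem}\label{main}
Assume $(\mathbb W_\lambda)$, $(\mathbb H_\lambda)$, $(\mathbb K)$ and
\begin{equation}\label{small}
\eps^2\le\lambda\le\ell^{-120}.
\end{equation}
There is a constant $C$, depending only on $T$, $M$ and $\sup_t\|u(t)\|_{C^3}$, such that with probability at least $1-C\eps/N$ the solution of \eqref{IPS} exists on $[0,T]$ and
\begin{equation}\label{rate}
\sup_{t\le T}\Big(\|\omega^N(t)-\omega(t)\|_{H^{-3}}+\max_{i\le N}\|X_i(t)-\bar X_i(t)\|_{C^1}\Big)\le C\,\ell^5\lambda^{1/20}.
\end{equation}
\end{theorem}

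Neither $T$ nor $u$ is required to be small. Since the $\bar X_i$ are independent, \eqref{rate} gives pathwise propagation of chaos for the positions and the weights of all elements at once.

Every smooth datum can be approximated in this way. In Section \ref{sec:data} we write $\omega(0)$ as the mean of a random particle ($D=0$) and as the mean of a random closed filament ($D=1$). Let $\sigma_1,\dots,\sigma_N$ be independent copies of either one, independent of the $B_i$.

\begin{corollary}\label{cor}
Let $r=r_N\le(\log N)^{-61}$ satisfy
\[
r\ge\frac{(\log N)^{122}}N\quad\text{for particles},\qquad r\ge\exp(-N^{1/122})\quad\text{for filaments}.
\]
Consider \eqref{IPS} in either of the following two forms:
\begin{itemize}
\item[(a)] $\omega_j^0=\sigma_j/N$, with the regularized law $\cK_N=\cK P_{r^2}$;
\item[(b)] $\omega_j^0=P_{r^2}\sigma_j/N$, with the exact law $\cK_N=\cK$.
\end{itemize}
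With probability tending to one, the solution exists on $[0,T]$ and the left side of \eqref{rate} is at most
\[
C\log^5(N/r)\Big(\frac{r^{D-1}\log(N/r)}N+r^2\Big)^{1/20},
\]
which tends to zero.
\end{corollary}

In particular the rate is algebraic for $r=N^{-\beta}$, with any $\beta\in(0,1)$ for particles and any $\beta>0$ for filaments. We have not optimized the exponents $120$ and $1/20$. We do not prove that convergence fails below the scale of Remark \ref{rem:scale}, and we do not treat particles or filaments of radius exactly zero. As in \cite{WZZ}, an element does not act on itself. In \eqref{vorton} the omitted terms vanish identically, while for filaments and smooth elements their omission is part of the model.

The random vortex method is due to Chorin \cite{Cho}. In two dimensions its convergence with a core was proved by Goodman \cite{Goo} and Long \cite{Lon}. Without a core it is covered by Osada \cite{Osa}, Fournier, Hauray and Mischler \cite{FHM} and Jabin and Wang \cite{JW}, and for general circulations by \cite{FHM,WZZ,FW}. The general results of \cite{BJS,BDJ} concern locally integrable kernels. For a recent result on scalar time-dependent weights see \cite{BCH}.

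Much less is known in three dimensions. The stochastic particle model was studied by Esposito and Pulvirenti \cite{EP} and by Fontbona \cite{Fo06,Fo10}, whose rate of convergence requires a core that shrinks logarithmically in $N$. The analysis of blob methods \cite{BM,MB} and of moderate interactions \cite{Oel,ORT} reaches algebraic cores, in a regime where neighbouring cores overlap. For the Euler equations the core was removed in \cite{CGH}, using the regularity of an initial grid, which Brownian motion destroys. Bessaih, Coghi and Flandoli \cite{BCF17,BCF19} obtained inviscid mean-field limits of filaments with smoothed kernels. The formulation by $N$ flows follows Constantin and Iyer \cite{CI} and Iyer and Mattingly \cite{IM}. In \cite{IM} each flow carries a full smooth copy of the initial datum, and the three-dimensional result is local in time. We know of no earlier convergence theorem for \eqref{NS} in which the core is smaller than the distance between the vortices.

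\subsection{Difficulties and methodology}
Below the particle spacing, the velocity $u_i$ is not close to $u$ in any uniform norm. Near a particle its gradient has size $1/(N\eps^3)$, which is almost $N^2$ in our range. Time integration helps, but estimates in absolute value still lose a power of $\ell$ in $\int|\nabla u_i(X_i)|\ud t$, and Gronwall's lemma would exponentiate this loss. So cancellations must be used. The usual results on regularization by noise do not apply, because $u_i$ depends on $B_i$.

We propagate two bounds by a stopping time. The flows are uniformly bi-Lipschitz, and the drift of every material point differs from $u$ by at most $\ell^{-1/2}$ in $L^2(0,T)$. The second bound lets us compare material points on distinct elements with independent diffusions, losing only a constant factor per point, down to the scale $\eps$. Girsanov transforms of a few particles at a time were used by Jabir, Talay and Toma\v sevi\'c \cite{JTT}. The comparison gives a density bound at all scales and occupation estimates for close encounters.

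Next we write the short-range part of the stretching kernel as a Laplacian and apply It\^o's formula to the difference of two material points. This is a two-body form of the It\^o--Tanaka trick of \cite{FGP}, which was applied to the stretching of a passive field in \cite{FMN}. It shows that the short-range stretching has a small time integral. After this integral is subtracted from the weights, the mollified vorticity obeys an $L^2$ estimate of the kind introduced by Oelschl\"ager \cite{Oel}, with constants independent of $N$. That estimate improves the two initial bounds and closes the argument.

\subsection{Organization of the paper}
Section \ref{sec:pre} collects kernel bounds and defines the stopping time. Section \ref{sec:unif} proves the density and occupation estimates. Section \ref{sec:near} controls the short-range stretching. Section \ref{sec:mf} contains the stability estimate and the proofs of Theorem \ref{main} and Corollary \ref{cor}.

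\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
Until Section \ref{sec:data} the hypotheses of Theorem \ref{main} are in force, and constants depend only on $T$, $M$ and $\sup_t\|u\|_{C^3}$. We may assume that $\ell$ is large, since otherwise the theorem is empty for large $C$. An event is called \emph{likely} if its complement has probability at most $Ce^{-\ell}=C\eps/N$.

For $z\in\T^3$, $|z|$ is the distance to $0$ and $\langle z\rangle=|z|+\eps$. Matrices carry the operator norm, and $(\nabla v)_{ab}=\partial_bv_a$. We write $\omega_j^0=\xi_jm_j$ with $m_j=|\omega_j^0|$ and $|\xi_j|=1$, and set
\[
\varrho_j(t)=X_j(t)_\#m_j,\qquad\varrho=\sum_j\varrho_j,\qquad\varrho_{\ne i}=\varrho-\varrho_i .
\]
By $(\mathbb H_\lambda)$ the mass of $\varrho$ is at most $2M$. We abbreviate $f(t,X_i(t,x))$ to $f(X_i)$, and omit the differential in time integrals when no confusion can arise.

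We use two standard facts, with $(\cF_t)$ the Brownian filtration. Khasminskii's lemma states that, for progressive $V\ge0$,
\begin{equation}\label{khas}
\E\Big[\int_{t_0}^TV\,\Big|\,\cF_{t_0}\Big]\le v\ \text{ a.s. for all }t_0\quad\Longrightarrow\quad\Pb\Big(\int_0^TV\ge2vz\Big)\le2e^{-z}.
\end{equation}
For a real continuous local martingale starting from $0$,
\begin{equation}\label{mart}
\Pb\Big(\sup_{t\le T}|\cM_t|\ge\sqrt{2vz},\ [\cM]_T\le v\Big)\le2e^{-z}.
\end{equation}

\subsection{Kernel estimates}
Let $\Gamma_s$ be the periodic heat kernel. For bounded $s$ it is comparable to $s^{-3/2}e^{-|z|^2/4s}$. For $p\ge1$ we have $|\nabla^p\Gamma_s|\le Cs^{-p/2}\Gamma_{2s}$, and $|\nabla^p\Gamma_s|\le Ce^{-s}$ if $s\ge1$. The norm $\|P_s\sigma\|_\infty$ is nonincreasing in $s$, and $\cK=\int_0^\infty\curl P_s\ud s$.

For $0<a<b\le1$ with $a\le\frac12$, define
\[
\Psi=\int_a^\infty\big(\min\{s,b\}-a\big)(\Gamma_s-1)\ud s,\qquad A(z)\alpha=\nabla_z\big(\nabla\Psi(z)\times\alpha\big)\quad(\alpha\in\R^3).
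\]
Integration by parts in $s$ gives $\Delta\Psi=-\int_a^b(\Gamma_s-1)\ud s$. Therefore
\begin{equation}\label{lap}
\cK(P_a-P_b)\sigma=-\curl(\Delta\Psi*\sigma),\qquad\nabla\cK(P_a-P_b)\sigma=-\int\Delta A(\cdot-z)\,\sigma(\mathrm dz).
\end{equation}
For $p=1,2,3$,
\begin{equation}\label{psi}
|\nabla^{p+1}\Psi|\le C\int_a^1\min\{s,b\}\,s^{-(p+1)/2}\,\Gamma_{2s}\ud s .
\end{equation}
Here the contribution of $s\ge1$, which is $O(b)$, is absorbed by that of $s\in[\frac12,1]$.

Let $\kappa_p^h$ be the integral in \eqref{psi} with $a=\eps^2$ and $b=h$, and let $\kappa_p=\kappa_p^1$. The Gaussian bounds and the Cauchy--Schwarz inequality give
\begin{equation}\label{kappa}
\kappa_p^h\le\kappa_p,\qquad C^{-1}\langle z\rangle^{-p}\le\kappa_p(z)\le C\langle z\rangle^{-p},\qquad(\kappa_2^h)^2\le\kappa_1^h\kappa_3 .
\end{equation}

\subsection{Local solutions and the stopping time}
In case (a), the functions $X_i-\mathrm{id}-\sqrt2B_i$ solve an ordinary differential equation in $(C^1)^N$ whose right side is Lipschitz on bounded sets. There is a unique solution, and it continues as long as the $\nabla X_i$ stay bounded.

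In case (b), the shifted fields $\omega_j(t,\cdot+\sqrt2B_j)$ solve, for each Brownian path, a system of Euler vorticity equations whose velocities are sums of translates of their Biot--Savart fields. Translations are isometries of $H^k$, so the classical energy method \cite[Chapter 3]{MB} applies without change. It gives a unique smooth solution, which continues as long as all $\|\omega_j\|_\infty$ and $\|\nabla u_j\|_\infty$ stay bounded.

In both cases the solution is adapted, and the $X_i(t)$ are volume-preserving diffeomorphisms. Put
\[
u_i^\eps=\sum_{j\ne i}\cK P_{\eps^2}\omega_j,\qquad r_i=u_i-u_i^\eps,\qquad D_i(t,x)=\int_0^t\nabla r_i(X_i)\nabla X_i .
\]
In case (a), $r_i$ and $D_i$ vanish. Let $R=1+\exp\int_0^T\|\nabla u\|_\infty$. Let $\tau_0$ be the supremum of the times up to $T$ before which the solution exists and satisfies, for all $i$,
\begin{equation}\label{boot}
\|\nabla X_i\|_\infty<R,\qquad\sup_x\int_0^t|u_i-u|^2(X_i)<\frac1\ell,\qquad\|r_i\|_\infty+\|D_i\|_\infty<\sqrt\eps .
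\end{equation}
Up to $\tau_0$ we have $|\omega_j|\le R\varrho_j$. Since $\det\nabla X_j=1$, the inverse of $X_j(t)$ is $R^2$-Lipschitz. Hence $\Gamma_s(X_j(t,x)-X_j(t,y))\le C\Gamma_{R^4s}(x-y)$ for $s\le2$, and $(\mathbb W_\lambda)$ yields
\begin{equation}\label{one}
\|P_s\varrho_j(t)\|_\infty\le C\lambda/s\qquad(\eps^2\le s\le2).
\end{equation}

\begin{lemma}\label{lem:crude}
In case (b) let $L=\eps^{-1/12}$. Up to time $\tau_0$,
\[
\varrho\le L\ud x,\qquad\sum_j\|\omega_j\|_{C^{1/2}}\le e^{CL},\qquad\|u_i\|_\infty\le CL,\qquad\|\nabla u_i\|_\infty\le CL^2,\qquad\|r_i\|_\infty\le CL\eps .
\]
\end{lemma}

\begin{proof}
Volume preservation gives the first bound. Thus $\sum_j|\omega_j|\le CL$, and the heat kernel formula for $\cK$ gives the third and the fifth.

For two labels $x,x'$, differentiate $\nabla X_i(t,x)^{-1}\nabla X_i(t,x')$ in time. The bounds on $\nabla X_i$ and on its inverse give $[\nabla X_i(t)]_{C^{1/2}}\le C\int_0^t[\nabla u_i]_{C^{1/2}}$. Since $\omega_j=(\nabla X_j\,\omega_j^0)\circ X_j^{-1}$, Schauder's estimate gives
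\[
[\nabla u_i]_{C^{1/2}}\le C\sum_j\|\omega_j\|_{C^{1/2}}\le CL\Big(1+\max_j[\nabla X_j]_{C^{1/2}}\Big).
\]
Gronwall's lemma proves the second bound. Finally, for $a\in(0,1)$,
\begin{equation}\label{holder}
\sum_j\|\nabla\cK(1-P_a)\omega_j\|_\infty\le Ca^{1/4}e^{CL},\qquad\sum_j\|\nabla\cK P_a\omega_j\|_\infty\le CL(1+\log(1/a)).
\end{equation}
Taking $a=e^{-C'L}$ with $C'$ large proves the fourth bound.
\end{proof}

In case (b) we have $\ell\le13\log L$, so $L$ is large and \eqref{boot} holds at $t=0$. In both cases, therefore, $\tau_0$ is a positive stopping time and the solution continues beyond it. If $\tau_0<T$, one of the inequalities in \eqref{boot} becomes an equality at $\tau_0$.

\section{Uniform density and occupation estimates}\label{sec:unif}

We first compare material points on distinct elements with independent diffusions.

\begin{lemma}\label{lem:gir}
Let $j_1,\dots,j_n$ be distinct, let $y_1,\dots,y_n\in\T^3$, and let $Z(t)=(X_{j_a}(t,y_a))_{a\le n}$. There is a constant $c_0$ such that, for $0\le t_0\le t\le T$ and bounded Borel $F\ge0$, on $\{t_0\le\tau_0\}$,
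\[
\E\big[F(Z(t))\mathbf 1_{t\le\tau_0}\,\big|\,\cF_{t_0}\big]\le C^n\|F\|_\infty^{1/\ell}\Big(P^{\otimes n}_{c_0(t-t_0)}F(Z(t_0))\Big)^{1-1/\ell}.
\]
In particular, with $P=P_{c_0(t-t_0)}$, the left side is at most
\begin{itemize}
\item[(i)] $C\big(1+P^{\otimes n}F(Z(t_0))\big)$, if $n\le3$ and $F\le C\eps^{-6}$;
\item[(ii)] $\prod_aC\big(1+Pf(Z_a(t_0))\big)$, if $F=f^{\otimes n}$ and $f\le C\eps^{-3}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\beta_a=(u_{j_a}-u)(Z_a)$ on $[t_0,\tau_0]$ and $\beta_a=0$ at other times. After $\tau_0$, redefine $Z_a$ to move with drift $u$ and noise $\sqrt2B_{j_a}$. Then $\mathrm dZ_a=(u(Z_a)+\beta_a)\ud t+\sqrt2\ud B_{j_a}$ after $t_0$, and $\int|\beta_a|^2\le1/\ell$. Define $\mathbb Q$ by the density
\[
\mathcal D=\exp\Big(-\frac1{\sqrt2}\sum_a\int\beta_a\cdot\mathrm dB_{j_a}-\frac14\sum_a\int|\beta_a|^2\Big).
\]
Under $\mathbb Q$, given $\cF_{t_0}$, the $Z_a$ are independent diffusions with the bounded drift $u$. Their transition densities are at most $C\Gamma_{c_0(t-t_0)}$ by Aronson's upper bound \cite{Aro}. Moreover
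\[
\E_{\mathbb Q}[\mathcal D^{-\ell}\mid\cF_{t_0}]\le\exp\Big(\frac{\ell^2-\ell}4\cdot\frac n\ell\Big)\le e^{n\ell/4}.
\]
Apply H\"older's inequality to $\E_{\mathbb Q}[F\mathcal D^{-1}\mid\cF_{t_0}]$ with exponents $\ell/(\ell-1)$ and $\ell$. This gives the first claim. The other two follow from $\eps^{-1/\ell}\le e$ and $z^{1-1/\ell}\le1+z$.
\end{proof}

\begin{lemma}\label{lem:dens}
There is a constant $C_1\ge M$ such that the following event is likely:
\[
\|P_s\varrho(t)\|_\infty\le C_1(1+\lambda\ell/s)\qquad\text{for all }t\le\tau_0,\ s\in[\eps^2,1].
\]
\end{lemma}

\begin{proof}
Fix $t,s,x$, and let $\zeta_j=P_s\varrho_j(t)(x)$. By \eqref{one}, $\zeta_j\le q:=C\lambda/s$ on $\{t\le\tau_0\}$, so that $e^{\zeta_j/q}\le1+2\zeta_j/q$. Expand the product over $j$ and apply Lemma \ref{lem:gir}(ii), with $t_0=0$, to each term and each choice of labels. Together with $(\mathbb H_\lambda)$ this gives
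\[
\E\big[\mathbf 1_{t\le\tau_0}e^{\sum_j\zeta_j/q}\big]\le\prod_j\Big(1+\frac Cq\int\big(1+\Gamma_{s+c_0t}(x-y)\big)m_j(\mathrm dy)\Big)\le\exp\Big(\frac Cq\Big(1+\frac\lambda s\Big)\Big).
\]
Consequently
\[
\Pb\big(t\le\tau_0,\ P_s\varrho(t)(x)>C(1+\lambda/s)+31q\ell\big)\le e^{-31\ell}.
\]

The function $P_s\varrho(t)(x)$ is $C\eps^{-5}$-Lipschitz in $(s,x)$. Between times $t'\le t\le\tau_0$ it changes by at most $C\eps^{-4}\max_j\|X_j(t)-X_j(t')\|_\infty$. Since $\|u_j\|_\infty\le C\eps^{-2}$, the Gaussian tail of Brownian increments makes it likely that this change is at most $C$ whenever $t-t'\le(\eps/N)^{10}$. It therefore suffices to have the bound on a grid of at most $Ce^{30\ell}$ points $(t,s,x)$, and a union bound concludes the proof.
\end{proof}

Let $\tau$ be the minimum of $\tau_0$ and the first time at which $\|P_s\varrho\|_\infty\ge2C_1(1+\lambda\ell/s)$ for some $s\in[\eps^2,1]$. Then $\tau=\tau_0$ is likely, and surely
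\begin{equation}\label{dens}
\|P_s\varrho(t)\|_\infty\le C(1+\lambda\ell/s)\qquad(t\le\tau,\ s\ge\eps^2).
\end{equation}
From now on $h$ stands for either of the two scales
\[
h_1=\lambda^{1/4},\qquad h_2=\lambda^{1/10}.
\]
For a material point $(i,x)$ write $Y_j(t,y)=X_i(t,x)-X_j(t,y)$, and define
\[
W_i(t,x)=1+\sum_{j\ne i}\int\kappa_3(Y_j)\ud m_j,\qquad V_i(t,x)=\sum_{j\ne i}\int\kappa_1^h(Y_j(t,y))\,W_j(t,y)\,m_j(\mathrm dy).
\]
Integrating \eqref{dens} in $s$ and using \eqref{small}, we find for $t\le\tau$
\begin{equation}\label{k1}
\kappa_1*\varrho\le C(1+\lambda\ell^2)\le C,\qquad\kappa_1^h*\varrho\le C(h\ell+\lambda\ell^2)\le Ch\ell .
\end{equation}
We also have $|u_i^\eps|\le C(1+\kappa_2*\varrho_{\ne i})$ and $|\nabla u_i^\eps|\le C(1+\kappa_3*\varrho_{\ne i})$. Hence \eqref{kappa}, \eqref{k1} and the Cauchy--Schwarz inequality give, for $t\le\tau$,
\begin{equation}\label{byW}
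|u_i(X_i)|^2+|\nabla u_i^\eps(X_i)|\le CW_i,\qquad(\kappa_2^h*\varrho_{\ne i})^2(X_i)\le Ch\ell\,W_i .
\end{equation}

\begin{proposition}\label{prop:occ}
It is likely that, for all $i$ and $x$,
\[
\int_0^\tau W_i(t,x)\ud t\le C\ell^2,\qquad\int_0^\tau V_i(t,x)\ud t\le Ch\ell^3 .
\]
\end{proposition}

\begin{proof}
Up to time $\tau$, the functions $W_i$ and $V_i$ are $C\eps^{-5}$-Lipschitz in $x$. It therefore suffices to treat $x$ in a grid $\mathcal G$ of mesh $\eps^7$. There are at most $Ce^{21\ell}$ pairs $(i,x)$ with $x\in\mathcal G$.

\emph{The bound on $W_i$.} For $t_0\le\tau$ and $\theta\ge0$, \eqref{dens} gives
\[
\|\kappa_3*P_\theta\varrho(t_0)\|_\infty\le Cg(\theta),\qquad g(\theta):=\int_{\eps^2}^1\Big(1+\frac{\lambda\ell}{s+\theta}\Big)\frac{\mathrm ds}s .
\]
The function $g$ is decreasing, $g\ge1$, and $\int_0^Tg(c_0\theta)\ud\theta\le C\ell(1+\lambda\ell^2)\le C\ell$. Lemma \ref{lem:gir}(i), applied with $n=2$ and summed over the second point, yields
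\[
\E[W_i(t,x)\mathbf 1_{t\le\tau}\mid\cF_{t_0}]\le Cg(c_0(t-t_0)).
\]
Now use \eqref{khas} with $v=C\ell$ and $z=22\ell$, and take a union bound.

\emph{The bound on $V_i$.} Split $W_j$ into the constant $1$, the contribution of the elements $k\notin\{i,j\}$, and the contribution of the element $i$. This splits $V_i$ as $V'+V''+V'''$. By \eqref{k1}, $V'\le Ch\ell$.

For $V''$ apply Lemma \ref{lem:gir}(i) to the three distinct elements $i,j,k$, with
\[
F(z_1,z_2,z_3)=(h\ell)^{-1}\kappa_1^h(z_1-z_2)\,\kappa_3(z_2-z_3)\le C\eps^{-6}.
\]
Summing over the third point gives a factor $Cg(c_0(t-t_0))$, uniformly in $z_2$. Summing next over the second point gives a factor $C$, by \eqref{k1}. Thus
\[
\E[V''(t)\mathbf 1_{t\le\tau}\mid\cF_{t_0}]\le Ch\ell\,g(c_0(t-t_0)).
\]
By \eqref{khas}, it is likely that $\int_0^\tau V''\le Ch\ell^3$ for all $i$ and all $x\in\mathcal G$.

In $V'''$ two of the three points share their noise, and we argue pathwise. Let $z$ be a label of the element $i$, and put
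\[
a=\langle X_i(t,x)-X_j(t,y)\rangle,\qquad b=\langle X_j(t,y)-X_i(t,z)\rangle .
\]
The bi-Lipschitz bound gives $a+b\ge R^{-2}\langle x-z\rangle$. Moreover $(a+b)/(ab^3)\le a^{-3}+2b^{-3}$. Using \eqref{kappa}, we obtain
\[
V'''(t)\le C\int\frac{W_i(t,x)+W_i(t,z)}{\langle x-z\rangle}\,m_i(\mathrm dz).
\]
By $(\mathbb W_\lambda)$, $\int\langle x-z\rangle^{-1}m_i(\mathrm dz)\le C\kappa_1*m_i(x)\le C\lambda\ell$. The bound on $W_i$, which holds for all labels, then gives $\int_0^\tau V'''\le C\lambda\ell^3\le Ch\ell^3$.
\end{proof}

\section{Stretching at short range}\label{sec:near}

Fix a material point $(i,x)$, and let $A$ be the kernel in \eqref{lap} for some $a<b$. Let $\alpha_j(t,y)\in\R^3$ be adapted and absolutely continuous in $t$, with $\alpha_j$ and $\dot\alpha_j$ bounded up to $\tau_0$. Set
\[
\Theta=\sum_{j\ne i}\int A(Y_j)\alpha_j\ud m_j .
\]
For $j\ne i$, the process $Y_j$ has drift $u_i(X_i)-u_j(X_j)$ and noise $\sqrt2(B_i-B_j)$. Since $A$ is smooth, It\^o's formula gives, for $t\le\tau_0$,
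\begin{equation}\label{ito}
\begin{aligned}
-2\int_0^t\sum_{j\ne i}\int\Delta A(Y_j)\alpha_j\ud m_j={}&\Theta(0)-\Theta(t)+\cM_t+\int_0^t\sum_{j\ne i}\int A(Y_j)\dot\alpha_j\ud m_j\\
&+\int_0^t\sum_{j\ne i}\int\big(u_i(X_i)-u_j(X_j)\big)\cdot\nabla A(Y_j)\alpha_j\ud m_j .
\end{aligned}
\end{equation}
Each entry of the martingale $\cM$ satisfies
\begin{equation}\label{qv}
\frac{\mathrm d[\cM]}{\mathrm dt}\le C\Big(\sum_{j\ne i}\int|\nabla A(Y_j)||\alpha_j|\ud m_j\Big)^2 .
\end{equation}
If $\alpha_j=\nabla X_j\,\xi_j$, then by \eqref{lap} the left side of \eqref{ito} equals $2\int_0^t\sum_{j\ne i}(\nabla\cK(P_a-P_b)\omega_j)(X_i)$.

Define the long-range velocity and the accumulated short-range stretching by
\[
u^h=\cK P_h\omega^N,\qquad E_i^h(t,x)=\int_0^t\nabla(u_i-u^h)(X_i)\,\nabla X_i .
\]
Then
\begin{equation}\label{defo}
\nabla X_i(t)=\mathrm{Id}+\int_0^t\nabla u^h(X_i)\nabla X_i+E_i^h(t).
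\end{equation}

\begin{proposition}\label{prop:near}
It is likely that, for all $i$, $x$ and $t\le\tau$,
\[
\int_0^t|u_i-u^h|^2(X_i)\le Ch\ell^3,\qquad|E_i^h(t,x)|\le C\sqrt h\,\ell^5 .
\]
\end{proposition}

\begin{proof}
We work on the event of Proposition \ref{prop:occ} and take $a=\eps^2$, $b=h$. Write
\[
u_i-u^h=v_i+r_i-\cK P_h\omega_i,\qquad v_i=\sum_{j\ne i}\cK(P_{\eps^2}-P_h)\omega_j .
\]
By \eqref{one}, $\|\cK P_h\omega_i\|_{C^1}\le C\lambda/h\le Ch$. By \eqref{boot} and \eqref{small}, $\|r_i\|_\infty^2\le\eps\le h$. By \eqref{lap}, \eqref{psi} and \eqref{byW},
\[
|v_i(X_i)|^2\le Ch\ell\,W_i,\qquad|\nabla v_i(X_i)|\le CW_i .
\]
Integration in time proves the first claim.

Let $J_j=\nabla X_j-D_j$. Then $\dot J_j=\nabla u_j^\eps(X_j)\nabla X_j$, so $|J_j|\le C$ and $|\dot J_j|\le CW_j$. We use \eqref{ito} with $\alpha_j=J_j\xi_j$. Its left side differs from $2\int_0^t\nabla v_i(X_i)$ by at most $C\sqrt\eps\int_0^tW_i\le C\sqrt h\,\ell^2$.

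On the right side, $|\Theta|\le Ch\ell$ by \eqref{k1}. By \eqref{kappa}, \eqref{byW} and the Cauchy--Schwarz inequality, the two time integrands are bounded by a constant times
\[
\sum_{j\ne i}\int\Big[\kappa_1^h(Y_j)W_j+\kappa_2^h(Y_j)\big(W_i^{1/2}+W_j^{1/2}\big)\Big]\mathrm dm_j\le V_i+C\sqrt{h\ell}\,W_i+\sqrt{W_iV_i}\,.
\]
The time integral of this expression is at most $C\sqrt h\,\ell^3$. By \eqref{qv} and \eqref{byW}, $[\cM]_\tau\le Ch\ell^3$. So \eqref{mart}, with $z=22\ell$, makes it likely that $\sup_{t\le\tau}|\cM_t|\le C\sqrt h\,\ell^2$ for all $i$ and all $x\in\mathcal G$.

It follows that
\[
S_i(t,x):=\int_0^t\nabla(u_i^\eps-u^h)(X_i)
\]
satisfies $|S_i|\le C\sqrt h\,\ell^3$ for $x\in\mathcal G$. Since $S_i$ is $C\eps^{-4}$-Lipschitz in $x$, the same bound holds for all $x$. Also $|\dot S_i|\le CW_i$. Integrating by parts in time,
\[
E_i^h(t)=D_i(t)+\int_0^t\dot S_iD_i+S_i(t)J_i(t)-\int_0^tS_i\dot J_i .
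\]
The right side is at most $C\sqrt\eps\,\ell^2+C\sqrt h\,\ell^5$, which proves the second claim.
\end{proof}

For the exact Biot--Savart law we must also control the scales below $\eps$. The crude bounds of Lemma \ref{lem:crude} are enough for this.

\begin{lemma}\label{lem:exact}
In case (b), it is likely that $\|r_i\|_\infty+\|D_i\|_\infty\le\frac12\sqrt\eps$ for all $i$ and all $t\le\tau_0$.
\end{lemma}

\begin{proof}
Recall that $\eps=L^{-12}$ and $\ell\le13L$. By \eqref{holder} we can choose $a=e^{-C_2L}<\eps^2$ such that $\sum_j\|\nabla\cK(1-P_a)\omega_j\|_\infty\le\eps$. Use \eqref{ito} with this $a$, with $b=\eps^2$, and with $\alpha_j=\nabla X_j\,\xi_j$. By \eqref{psi}, $\|A\|_{L^1}+\|\nabla A\|_{L^1}\le C\eps$. Lemma \ref{lem:crude} then gives $|\Theta|\le CL\eps$, bounds the time integrands by $CL^3\eps$, and gives $[\cM]_{\tau_0}\le CL^2\eps^2$.

The left side of \eqref{ito} is $CLa^{-1/2}$-Lipschitz in $x$. On a grid of mesh $a$ there are at most $e^{CL}$ pairs $(i,x)$. By \eqref{mart}, with $z$ a large multiple of $L$, it is likely that $|\cM|\le CL^{3/2}\eps$ for all these pairs. Hence it is likely that
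\[
\Big|\int_0^t\nabla r_i(X_i)\Big|\le CL^3\eps\qquad\text{for all }i,\ x\text{ and }t\le\tau_0 .
\]
Since $|\partial_t\nabla X_i|\le CL^2$, integration by parts gives $|D_i|\le CL^5\eps=CL^{-7}$. Finally, $\|r_i\|_\infty\le CL^{-11}$, $\sqrt\eps=L^{-6}$, and $L$ is large.
\end{proof}

\section{Mean-field limits}\label{sec:mf}

\subsection{Stability of the vorticity}
In this subsection $h=h_1$ and $P=P_{h/2}$. Note that $\lambda=h^4$, and that $\|P\varrho\|_\infty\le C$ up to $\tau$ by \eqref{dens}.

\begin{proposition}\label{prop:stab}
It is likely that $\sup_{t\le\tau}\|P(\omega^N-\omega)\|_{L^2}\le C\sqrt h\,\ell^5$.
\end{proposition}

\begin{proof}
We remove the short-range stretching from the weights by setting
\[
\tilde\omega_j=X_j(t)_\#\big((\nabla X_j-E_j^h)\,\omega_j^0\big),\qquad\tilde\omega=\sum_j\tilde\omega_j,\qquad e=P(\tilde\omega-\omega).
\]
By \eqref{defo}, It\^o's formula and \eqref{NS},
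\[
\mathrm de=(\Delta e-\dv F+G)\ud t-\sqrt2\sum_j(\mathrm dB_j\cdot\nabla)P\tilde\omega_j .
\]
Here $\dv(v\otimes\sigma)=\sum_k\partial_k(v_k\sigma)$, and
\[
F=P\Big[\sum_j(u_j-u)\otimes\tilde\omega_j+u\otimes(\tilde\omega-\omega)\Big],\qquad G=P\big[\nabla(u^h-u)\,\omega^N+\nabla u\,(\omega^N-\omega)\big].
\]
We work on the event of Proposition \ref{prop:near}, for $t\le\tau$. There $|\tilde\omega_j|\le C\varrho_j$ and $|\tilde\omega-\omega^N|\le C\sqrt h\,\ell^5\varrho$. Hence
\begin{equation}\label{etoomega}
\|e\|_{L^2}\le C,\qquad\|P(\omega^N-\omega)\|_{L^2}\le\|e\|_{L^2}+C\sqrt h\,\ell^5 .
\end{equation}

We need three elementary bounds. The Cauchy--Schwarz inequality and $\|P\varrho\|_\infty\le C$ give
\begin{equation}\label{schur}
\Big\|P\sum_jf_j\varrho_j\Big\|_{L^2}^2\le C\sum_j\int|f_j|^2\ud\varrho_j,\qquad\int|Pf|^2\ud\varrho\le C\|f\|_{L^2}^2 .
\end{equation}
If $|\sigma|\le C(\varrho+\mathrm dx)$, then $|z|\Gamma_{h/2}(z)\le C\sqrt h\,\Gamma_h(z)$ and \eqref{dens} give
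\begin{equation}\label{comm}
\|P(\phi\sigma)-\phi P\sigma\|_\infty\le C\sqrt h\,\|\nabla\phi\|_\infty .
\end{equation}

Now $u^h-u=P\cK P(\omega^N-\omega)+(P_h-1)u$, and $\cK$ maps $L^2$ to $H^1$. The second bound in \eqref{schur} yields
\[
\int\big(|u^h-u|^2+|\nabla(u^h-u)|^2\big)\ud\varrho\le C\|P(\omega^N-\omega)\|_{L^2}^2+Ch^2 .
\]
Apply the first bound in \eqref{schur} to the first terms of $F$ and $G$. Apply \eqref{comm}, with $\phi=u$ and $\phi=\nabla u$, to their second terms. With \eqref{etoomega} we obtain
\[
\|F\|_{L^2}^2+\|G\|_{L^2}^2\le C\big(\|e\|_{L^2}^2+h\ell^{10}+n(t)\big),\qquad n(t)=\sum_j\int|u_j-u^h|^2\ud\varrho_j .
\]
By Proposition \ref{prop:near}, $\int_0^\tau n\le Ch\ell^3$. The noise is controlled by \eqref{one}:
\[
\sum_j\|\nabla P\tilde\omega_j\|_{L^2}^2\le\frac Ch\sum_j\|P_h\varrho_j\|_\infty\,\varrho_j(\T^3)\le\frac{C\lambda}{h^2}=Ch^2 .
\]

It\^o's formula for $\|e\|_{L^2}^2$ and Young's inequality therefore give
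\[
\|e(t)\|_{L^2}^2\le\|e(0)\|_{L^2}^2+C\int_0^t\|e\|_{L^2}^2+Ch\ell^{10}+\cM_t,\qquad[\cM]_\tau\le Ch^2 .
\]
By $(\mathbb H_\lambda)$, $\|e(0)\|_{L^2}^2\le C\lambda/h^2=Ch^2$. By \eqref{mart}, it is likely that $\sup_{t\le\tau}|\cM_t|\le Ch\sqrt\ell$. Gronwall's lemma and \eqref{etoomega} complete the proof.
\end{proof}

\subsection{Convergence of the flows}

\begin{proof}[Proof of Theorem \ref{main}]
We intersect the likely events of Lemma \ref{lem:dens}, Proposition \ref{prop:near} with $h=h_2$, Proposition \ref{prop:stab} and, in case (b), Lemma \ref{lem:exact}. On this intersection $\tau=\tau_0$. Put
\[
\delta=\ell^5\lambda^{1/20}=\ell^5\sqrt{h_2}\,.
\]
By \eqref{small}, $\delta\le1/\ell$. Write
\[
u^{h_2}-u=\cK P_{h_2-h_1/2}\,P_{h_1/2}(\omega^N-\omega)+(P_{h_2}-1)u .
\]
For $s\le1$, the operator $\cK P_s$ maps $L^2$ to $C^1$ with norm at most $Cs^{-3/4}$, as one sees from Fourier series. Since $\sqrt{h_1}=h_2^{5/4}$, Proposition \ref{prop:stab} gives, for $t\le\tau_0$,
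\begin{equation}\label{far}
\|u^{h_2}-u\|_{C^1}\le Ch_2^{-3/4}\sqrt{h_1}\,\ell^5+Ch_2\le C\delta .
\end{equation}
Together with Proposition \ref{prop:near}, this yields
\begin{equation}\label{energy}
\max_i\sup_x\int_0^{\tau_0}|u_i-u|^2(X_i)\le C\delta^2\le C\ell^{-2}.
\end{equation}

The flows $X_i$ and $\bar X_i$ have the same noise, and $u$ is Lipschitz. So \eqref{energy} and Gronwall's lemma give $\|X_i-\bar X_i\|_\infty\le C\delta$. Next, by \eqref{defo},
\[
\nabla X_i-\nabla\bar X_i=\int_0^t\big(\nabla u^{h_2}(X_i)\nabla X_i-\nabla u(\bar X_i)\nabla\bar X_i\big)+E_i^{h_2}.
\]
We have $|E_i^{h_2}|\le C\delta$ and, by \eqref{far}, $|\nabla u^{h_2}(X_i)-\nabla u(\bar X_i)|\le C\delta$. Another application of Gronwall's lemma gives $\|\nabla X_i-\nabla\bar X_i\|_\infty\le C\delta$ up to $\tau_0$. In particular $\|\nabla X_i\|_\infty\le R-1+C/\ell$.

For large $\ell$, all three inequalities in \eqref{boot} are thus still strict at $\tau_0$. Hence $\tau_0=T$, and the bound on the flows in \eqref{rate} holds. Finally, $\omega^N-\omega$ has bounded total variation and $H^3\subset C^1$. So $\|(1-P_{h_1/2})(\omega^N-\omega)\|_{H^{-3}}\le C\sqrt{h_1}$, and Proposition \ref{prop:stab} gives the bound on the vorticity.
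\end{proof}

\subsection{Initial data}\label{sec:data}
Constants may now depend on $u$ and $T$. For $D\in\{0,1\}$ we construct a random vector measure $\sigma$ such that
\begin{equation}\label{sample}
\E\sigma=\omega(0),\qquad\E|\sigma|\le C\ud x,\qquad\|P_s|\sigma|\|_\infty\le Cs^{(D-3)/2}\quad(0<s\le1).
\end{equation}
For $D=0$, take $\sigma=\omega(0,x)\delta_x$ with $x$ uniformly distributed.

For $D=1$, let $u^1,u^2,u^3$ be the components of $u(0)$, so that $\omega(0)=\sum_a\nabla u^a\times e_a$. Let $\Lambda=1+2\|\nabla u(0)\|_\infty$. For each cyclic permutation $(a,b,c)$ of $(1,2,3)$, consider the map
\[
\T^3\ni x\mapsto(x_b+u^a(x)/\Lambda,\ x_a)\in\T^2 .
\]
Its fibres $\gamma_{a,z}$, $z\in\T^2$, are closed curves, and each is a graph over $x_c$ with slope at most one. With the appropriate orientation, the coarea formula gives
\[
\int_{\T^2}[\gamma_{a,z}]\ud z=(e_b+\nabla u^a/\Lambda)\times e_a .
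\]
Let $\gamma^0_{a,z}$ be the straight fibres obtained when $u^a=0$. Choose $a$ and $z$ uniformly, and let $\sigma$ be $6\Lambda[\gamma_{a,z}]$ or $-6\Lambda[\gamma^0_{a,z}]$ with equal probability. Then \eqref{sample} holds.

\begin{proof}[Proof of Corollary \ref{cor}]
Put $\ell_r=\log(N/r)$ and $\lambda=C_3(r^{D-1}\ell_r/N+r^2)$, with $C_3$ large. The assumptions on $r$ imply $\lambda\ell_r^{120}\to0$.

For $s\in[r^2,1]$, the variables $N^{-1}P_s|\sigma_j|(x)$ are independent and bounded by $q=Cr^{D-1}/(Ns)$, and their sum has mean at most $C$. This gives $(\mathbb W_\lambda)$ for the elements $\sigma_j/N$, with $\eps=r$. By Chernoff's bound, the sum exceeds $C+zq$ with probability at most $e^{-z}$. A union bound over a grid of mesh $r^5$ in $(s,x)$, with $z=21\ell_r$, gives the first part of $(\mathbb H_\lambda)$ with probability tending to one. Since $\|\sigma_j\|_{H^{-2}}\le C$,
\[
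\E\Big\|\frac1N\sum_j\sigma_j-\omega(0)\Big\|_{H^{-2}}^2\le\frac CN,
\]
and Markov's inequality gives the second part. In case (a) we apply Theorem \ref{main} conditionally on the $\sigma_j$, with $\eps=r$.

In case (b) we have $P_s|\omega_j^0|\le N^{-1}P_{s+r^2}|\sigma_j|$. So the two sup-norm conditions hold for all $s\in(0,1]$. The $H^{-2}$ error increases by at most $Cr^2$, which is allowed for large $C_3$. Moreover $\sum_j\|\omega_j^0\|_{C^{1/2}}\le Cr^{-4}$. Hence $(\mathbb K)$(b) holds with $\eps=(N+Cr^{-4})^{-12}$. For this choice $\eps\le r$ and $\ell\le C\ell_r$, so \eqref{small} holds for large $N$ and Theorem \ref{main} applies again.
\end{proof}

\end{document}
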